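\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\refnum}{}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thm*}{Theorem \refnum}
\newtheorem*{cor*}{Corollary \refnum}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\hb}{\widehat{\beta}}
\DeclareMathOperator{\GL}{GL}

\title[Critical exponents for measure equivalence]{Critical exponents for measure equivalence of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify up to $L^p$ measure equivalence, for every $p$, the central products of a jet group $J^{c-1}(\R^k,\R^n)$ with rational two-step nilpotent groups of a fixed dimension. Two non-isomorphic such groups are $L^p$ measure equivalent if and only if $p<k+c/2$. In particular, the critical exponent is not attained, and it is unbounded already in nilpotency class three.
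\end{abstract}

\maketitle

\section*{Introduction}

Quantitative measure equivalence, in the sense of \cite{BFS, DKLMT}, compares two groups through the integrability of the cocycles of a coupling. For nilpotent groups, it gives a scale of relations between two classical ones. At one end, quasi-isometric nilpotent groups are $L^\infty$ measure equivalent \cite{Shalom}, and they are conjectured to have isomorphic real Malcev completions. At the other end, two nilpotent groups are $L^1$ measure equivalent if and only if their associated Carnot groups are isomorphic. Here one implication is due to T.~Austin \cite{Austin} and P.~Pansu \cite{Pansu}, and the other to T.~Delabie, C.~Llosa Isenrich, and R.~Tessera \cite{DLT}.

\medskip

Let $G$ and $H$ be non-isomorphic simply-connected nilpotent Lie groups with the same Carnot group. The exponents $p$ for which they are $L^p$ measure equivalent form an interval $[0,p_0)$ or $[0,p_0]$, where $p_0=p_{ME}(G,H)>1$. The problem of computing $p_0$ is posed in \cite[Sections 1.4 and 1.5]{DLT}, together with the question whether the interval is closed when $p_0$ is finite. That paper answers neither for any pair. For the central product $H_c$ of the model filiform group of class $c$ with the Heisenberg group, it proves that
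\[
c/2\;\le\; p_{ME}(H_c,\mathrm{gr}\,H_c)\;\le\; c+1 \;.
\]

\medskip

In this note, we answer both questions for all pairs in the following families. Fix integers $k,n\geq1$, $m\ge2$, and $c\geq3$. Let $\Pol$ be the space of polynomial maps $\R^k\to\R^n$ of degree at most $c-1$. For a bilinear map $\beta\colon\Z^m\times\Z^m\to\Z^n$, let $G_\beta$ be the space $\R^k\times\R^m\times\Pol$ with the product
\begin{equation}\label{eq:law}
(x,v,P)\,(x',v',P') \;:=\; \big(x+x',\; v+v',\; P+P'(\,\cdot-x)+\beta(v,v')\big)\;.
\end{equation}
It is the central product of the jet group $J^{c-1}(\R^k,\R^n)$ with the two-step nilpotent group defined by $\beta$. It has class $c$, its Carnot group is $G_0$, and its integer points form a lattice $\Gamma_\beta$.

\renewcommand{\refnum}{\ref{thm:main}}
\begin{thm*}
Suppose that $G_\beta$ and $G_{\beta'}$ are not isomorphic, and set $p_0:=k+c/2$. Then $\Gamma_\beta$ and $\Gamma_{\beta'}$ admit a coupling whose two cocycles have tail $O(t^{-p_0})$, and no coupling whose two cocycles have tail $o(t^{-p_0})$. In particular, they are $L^p$ measure equivalent if and only if $p<k+c/2$.
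\end{thm*}

The last statement is equivalent to the same statement for the Lie groups, see \cite[Section 1.1]{DLT}. The groups $H_c$ occur for $k=1$.

The exponent depends on $k$, which is seen neither by the nilpotency class nor by Y.~Cornulier's constant $e$, \cite{Cornulier}; the latter equals $2/c$ whenever $G_\beta\not\cong G_0$. In \cite[Section 1.5]{DLT}, it is discussed whether the critical exponent for orbit equivalence with the Carnot group might be $1/e$, and whether it agrees with $p_{ME}$. Here $p_{ME}=k+1/e$, so these cannot both hold. We also get the following consequence.

\renewcommand{\refnum}{\ref{cor:family}}
\begin{cor*}
For every $p<\infty$, there are infinitely many finitely generated torsion-free nilpotent groups of class three which are pairwise $L^p$ measure equivalent and have pairwise non-isomorphic real Malcev completions.
\end{cor*}

We do not decide whether $p_0$ is finite for arbitrary non-isomorphic groups, which would imply the quasi-isometry conjecture, and we make no claim about orbit equivalence.

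\medskip

The integer $k$ enters as a degree of connectivity. We start from a dyadic coupling, in the spirit of the F{\o}lner tilings of \cite{DKLMT, DLT}, whose cocycles jump across walls. We then change the fundamental domains so that the large values of the cocycles are confined near sets of codimension $k+1$. For this we combine three known ideas: Whitney-type coverings, as in \cite{LS}; the singular projection onto a skeleton, as used for Sobolev maps by R.~Hardt and F.-H.~Lin \cite{HL}; and the filling of $k$-cells in jet groups by jets of functions, due to R.~Young \cite{Young} and to S.~Wenger and R.~Young \cite{WY}.

The obstruction is a cup product of degree $k+2$, of the kind studied for quasi-isometries in \cite{Sauer, AY}. As in \cite{DLT}, its non-degeneracy comes from a theorem of M.~Cantrell. The relevant form is not integrable at the exponent $p_0$, and we evaluate it only on those level sets which avoid the largest values of the cocycle. For groups of different growth, the critical exponent was shown not to be attained by C.~Correia \cite{Correia}.

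\section{Couplings and cocycles}

Let $\Gamma$ and $\Lambda$ be finitely generated groups, with word lengths $|\cdot|$ and left-invariant word metrics $d$. Let $\Gamma$ act on the right on a probability space $(X,\mu)$, preserving $\mu$. A \emph{cocycle} is a measurable map $\alpha\colon X\times\Gamma\to\Lambda$ such that
\[
\alpha(\omega,\gamma\gamma')\;=\;\alpha(\omega,\gamma)\,\alpha(\omega\cdot\gamma,\gamma')\;.
\]
It is $L^p$ if $|\alpha(\cdot,\gamma)|\in L^p(X)$ for every $\gamma$. It has \emph{tail} $O(t^{-p})$ if $\mu\{|\alpha(\cdot,\gamma)|>t\}=O(t^{-p})$ as $t\to\infty$ for every $\gamma$, and similarly for $o(t^{-p})$. It suffices to check these conditions on generators. An $L^p$ cocycle has tail $o(t^{-p})$, and a cocycle with tail $O(t^{-p})$ is $L^q$ for all $q<p$.

\medskip

A \emph{coupling} is a standard measure space $\Omega$ with commuting free measure-preserving actions of $\Lambda$ on the left and of $\Gamma$ on the right, together with a fundamental domain of finite measure for each action. If $X$ is the fundamental domain for $\Lambda$, with its normalized measure, then the equation
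\[
\omega\gamma=\alpha(\omega,\gamma)\,(\omega\cdot\gamma)\;, \qquad \omega,\ \omega\cdot\gamma\in X\;,
\]
defines an action of $\Gamma$ on $X$ and a cocycle $\alpha$. Exchanging the roles of the groups gives a second cocycle. The groups are \emph{$L^p$ measure equivalent} if they admit a coupling whose two cocycles are $L^p$.

The two fundamental domains are chosen independently of each other. For any measurable $u\colon X\to\Lambda$, replacing $X$ by $\{u(\omega)^{-1}\omega\}$ replaces $\alpha$ by the \emph{cohomologous} cocycle $u(\omega)^{-1}\alpha(\omega,\gamma)u(\omega\cdot\gamma)$, and leaves the second cocycle unchanged.

\medskip

For a nilpotent group $\Gamma$, we write $\frac1R\gamma_R\to g$ when $\gamma_R\in\Gamma$, rescaled by $1/R$, converges to the point $g$ of the asymptotic cone, which is the associated Carnot group.

\begin{thm}[{\cite{Cantrell}, see also the appendix of \cite{DLT}}]\label{thm:cantrell}
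Let $\alpha\colon X\times\Gamma\to\Lambda$ be a cocycle of an ergodic coupling of finitely generated nilpotent groups, both of whose cocycles are $L^1$. Then there is an isomorphism $\Psi$ between the associated Carnot groups such that $\frac1R\gamma_R\to g$ implies $\frac1R\alpha(\cdot,\gamma_R)\to\Psi(g)$ in probability.
\end{thm}

\section{Central products with jet groups}

We keep $k,m,n,c$ fixed. We write $A\lesssim B$ for $A\le CB$, where $C$ depends only on the groups and on data that have been fixed beforehand, and $A\asymp B$ for $A\lesssim B\lesssim A$.

Let $\hb\colon\wedge^2\R^m\to\R^n$ be given by $\hb(v\wedge v'):=\beta(v,v')-\beta(v',v)$. The Lie algebra of $G_\beta$ is $\g_\beta=\R^k\oplus\R^m\oplus\Pol$, with the non-trivial brackets
\[
[x,P]=-\partial_xP\;,\qquad [v,v']=\hb(v\wedge v')\;,
\]
where $\R^n\subset\Pol$ is the space of constants. For $j\geq2$, the $j$-th term of the lower central series consists of the polynomials of degree at most $c-j$. Since $c\geq3$, the Carnot algebra of $\g_\beta$ is $\g_0$, and
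\begin{equation}\label{eq:centralizer}
\text{the centralizer of } [\g_\beta,\g_\beta] \text{ is } \R^m\oplus\Pol\;.
\end{equation}
The centre of $\g_0$ is $\R^m\oplus\R^n$. We denote by $\pi$ the homomorphism $(x,v,P)\mapsto(x,v)$.

\medskip

The lattice $\Gamma_\beta$ consists of the points for which $x$, $v$, and the coefficients of $P$ are integral. Let $d$ denote also a left-invariant Riemannian distance on $G_\beta$; on $\Gamma_\beta$ it is comparable to the word metric. By \eqref{eq:law},
\[
(x,v,P)^{-1}(x',v',P')=\big(x'-x,\;v'-v,\;(P'-P)(\,\cdot+x)-\beta(v,v'-v)\big)\;.
\]
Hence the ball-box estimate \cite{Guivarch} says that, for $\ell\geq1$, the distance between these two points is $\lesssim\ell$ if and only if
\begin{equation}\label{eq:box}
|x'-x|+|v'-v|\lesssim\ell \quad\text{and}\quad
\big|\partial^\nu\big(P'-P-\beta(v,v'-v)\big)(x)\big|\lesssim\ell^{\,c-|\nu|}
\end{equation}
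for all multi-indices $\nu$ with $|\nu|\le c-1$. Note also that left translations are affine maps of $\R^k\times\R^m\times\Pol$.

\section{Fillings of simplices}

We first extend sections of $G_\beta\to\R^k$.

\begin{lem}\label{lem:whitney}
Let $E\subset\R^k$ be a non-empty compact set, and $v\colon\R^k\to\R^m$ an affine $L$-Lipschitz map. Let $\Phi(x)=(x,v(x),P_x)$ be a Borel map $E\to G_\beta$ such that
\[
d(\Phi(x),\Phi(y))\le L\,(1+|x-y|)\;.
\]
Then $\Phi$ has a Borel extension to $\R^k$ of the same form, which satisfies the same inequality with a constant depending only on $L$ and $G_\beta$.
\end{lem}

\begin{proof}
Set $Q_x:=\beta\big(v(x),v(x)-v(\cdot)\big)\in\Pol$. Then
\[
Q_y-Q_x-\beta\big(v(x),v(y)-v(x)\big)=\beta\big(v(y)-v(x),\,v(y)-v(\cdot)\big)\;.
\]
The right-hand side is an affine function whose value at $x$ is $\lesssim|x-y|^2$ and whose gradient is $\lesssim|x-y|$. So, by \eqref{eq:box}, the inequality for $\Phi$ is equivalent, up to constants, to
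\begin{equation}\label{eq:W}
|\partial^\nu(T_y-T_x)(x)|\lesssim(1+|x-y|)^{c-|\nu|}\;,\qquad\text{where } T_x:=P_x-Q_x\;.
\end{equation}

Let $E_0$ be a maximal $1$-separated subset of $E$. On $E_0$, we can replace $1+|x-y|$ by $|x-y|$ in \eqref{eq:W}. By Whitney's extension theorem \cite[Chapter VI, Section 2]{Stein}, there is $F\colon\R^k\to\R^n$ whose derivatives of order $c-1$ are Lipschitz with constant $\lesssim1$, and whose Taylor polynomial $\widetilde T_x\in\Pol$ equals $T_x$ for $x\in E_0$. (To reduce to the inhomogeneous statement of \cite{Stein}, subtract one of the polynomials and rescale $E_0$ to diameter one.)

The field $\widetilde T$ satisfies \eqref{eq:W} by Taylor's formula. For $x\in E$, comparison with a point of $E_0$ at distance at most one gives $|\partial^\nu(T_x-\widetilde T_x)(x)|\lesssim1$. Hence \eqref{eq:W} holds on $\R^k$ if we set $T_x:=\widetilde T_x$ for $x\notin E$.
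\end{proof}

\medskip

Fix $M\geq1$. We say that an ordered tuple $g=(g_0,\dots,g_j)$ of points $g_i=(x_i,v_i,P_i)$ of $\Gamma_\beta$, with $j\le k$, is \emph{admissible at scale} $\ell\geq1$ if:
\begin{itemize}
\item the mutual distances of the $g_i$ are at most $M\ell$;
\item for $i\geq1$, the point $x_i$ is at distance at least $\ell$ from the affine hull of $x_0,\dots,x_{i-1}$.
\end{itemize}
Subtuples and left translates of $g$ are admissible at the same scale. If $j\geq1$, then $\ell\asymp|x_1-x_0|$. The vectors $(x_i-x_0)/\ell$ are bounded and have Gram determinant at least one. Therefore, on the standard simplex $\Delta^j$,
\begin{equation}\label{eq:bilip}
\Big|\sum_i(t_i-t_i')\,x_i\Big|\asymp\ell\,\|t-t'\|_1\;.
\end{equation}

\begin{prop}\label{prop:fill}
One can assign to every admissible tuple $g$ a Borel map $\Phi_g\colon\Delta^j\to G_\beta$ so that:
\begin{enumerate}
\item $\Phi_g$ sends the vertices to the $g_i$, and restricts on each face to the map of the corresponding subtuple;
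\item $\Phi_{\lambda g}=\lambda\Phi_g$ for $\lambda\in\Gamma_\beta$;
\item the following holds. Let $(g_i)_{i\in I}$ be a finite ordered family in which every subtuple of at most $k+1$ elements is admissible at scale $\ell$. For a probability vector $t$ on $I$ with at most $k+1$ non-zero entries, let $\Phi(t)$ be the value at $t$ of the map assigned to the support of $t$. Then, for any two such vectors,
\begin{equation}\label{eq:fill}
d(\Phi(t),\Phi(t'))\lesssim1+\ell\,\|t-t'\|_1\;.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on $j$, proving \eqref{eq:fill} for supports of at most $j+1$ elements, and requiring also that $\pi\Phi_g(t)=\sum_it_i(x_i,v_i)$. The case $j=0$ is clear.

Let $g=(g_0,\dots,g_j)$ be admissible at scale $\ell$, with $1\le j\le k$. By induction, $\Phi_g$ is defined on $\partial\Delta^j$ and satisfies \eqref{eq:fill} there. By \eqref{eq:bilip}, we can identify $\Delta^j$ with the simplex spanned by the $x_i$ in $\R^k$. On it, $\sum_it_iv_i$ is an affine function of $x$ with Lipschitz constant $\lesssim1$, and we extend it to $\R^k$ by orthogonal projection. Lemma \ref{lem:whitney} now extends $\Phi_g$ to $\Delta^j$, so that \eqref{eq:fill} holds on $\Delta^j$. We do this for one tuple in each $\Gamma_\beta$-orbit, and use (2) for the others.

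It remains to compare points $t,t'$ in different simplices of dimension at most $j$. If $\|t-t'\|_1\geq1$, we pass through a vertex of each simplex and get a distance $\lesssim\ell$. Otherwise, let $t''$ be the normalization of the vector $(\min(t_i,t_i'))_i$. It belongs to both simplices, and it is at $\|\cdot\|_1$-distance at most $\|t-t'\|_1$ from $t$ and from $t'$. So \eqref{eq:fill} follows by passing through $t''$.
\end{proof}

\section{Smoothing of cocycles}

Let $\Gamma$ be a finitely generated nilpotent group, and $\alpha\colon X\times\Gamma\to\Gamma_\beta$ a cocycle. For $K>0$, we define the \emph{radius} $r(\omega)$ as the least integer $r\geq1$ such that
\[
|\alpha(\omega,\gamma)|\le K\max(r,|\gamma|)\qquad\text{for all }\gamma\in\Gamma\;.
\]
Let $W_\Gamma:=([0,1]^2)^\Gamma$ be the Bernoulli shift.

\begin{prop}\label{prop:smooth}
Suppose that $\mu\{r>t\}=O(t^{-q})$ for some $K,q>0$. Then, over $X\times W_\Gamma$, the cocycle $\alpha$ is cohomologous to a cocycle with tail $O(t^{-q-k-1})$.
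\end{prop}

\begin{proof}
A point of $X\times W_\Gamma$ gives a map $f:=\alpha(\omega,\cdot)\colon\Gamma\to\Gamma_\beta$ and independent uniform labels $\zeta_\gamma,\xi_\gamma\in[0,1]$. From these we construct a map $f'\colon\Gamma\to\Gamma_\beta$, by measurable rules that commute with the left translations of $\Gamma$ and of $\Gamma_\beta$. Then $\alpha'(\gamma):=f'(e)^{-1}f'(\gamma)$ is a cocycle cohomologous to $\alpha$, through $u:=f'(e)$.

\smallskip

\emph{The scale.} Set
\[
\ell_\gamma:=\min_{\gamma'\in\Gamma}\Big(r(\omega\cdot\gamma')+\tfrac1{100}\,d(\gamma,\gamma')\Big)\;.
\]
Then $1\le\ell_\gamma\le r(\omega\cdot\gamma)$, and $\gamma\mapsto\ell_\gamma$ is $\frac1{100}$-Lipschitz. Passing through a point where the minimum is attained, we get
\begin{equation}\label{eq:coarse}
d(f(\gamma),f(\gamma'))\lesssim\ell_\gamma+d(\gamma,\gamma')\;.
\end{equation}

\smallskip

\emph{The net.} Let $\chi(\gamma)$ be the shortest initial segment of the binary expansion of $\zeta_\gamma$ which is not an initial segment of $\zeta_{\gamma'}$ for any $\gamma'$ with $0<d(\gamma,\gamma')\le20\ell_\gamma$. We enumerate the finite binary words, and regard $\chi(\gamma)$ as a positive integer. Then $\chi(\gamma)\ne\chi(\gamma')$ for all such $\gamma'$.

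Going through $\Gamma$ in increasing order of $\chi$, we put $\gamma$ into a set $V$ unless some $i$ already in $V$ has $d(\gamma,i)<\min(\ell_\gamma,\ell_i)$. Thus every $\gamma$ satisfies $d(\gamma,i)<\ell_i$ for some $i\in V$.

We call distinct $i,j\in V$ \emph{adjacent} if $d(i,j)\le10\max(\ell_i,\ell_j)$. In this case $\frac9{10}\le\ell_i/\ell_j\le\frac{10}9$ and $\chi(i)\neq\chi(j)$. The points adjacent to $i$ are $\frac9{10}\ell_i$-separated and lie in a ball of radius $12\ell_i$. Since $\Gamma$ is doubling, their number is bounded.

\smallskip

\emph{General position.} Going through $V$ in increasing order of $\chi$, we set $g_i:=f(i)\,(y_i,0,0)$, where $y_i\in\Z^k$ is the lexicographically first vector such that:
\begin{itemize}
\item $|y_i|_\infty\le M_0\ell_i$;
\item $x(g_i)$ is at distance at least $2\ell_i$ from the affine hull of every non-empty set of at most $k$ points $x(g_j)$, with $j$ adjacent to $i$ and $\chi(j)<\chi(i)$.
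\end{itemize}
There are boundedly many such hulls. Each lies in a hyperplane, so it excludes $\lesssim M_0^{k-1}\ell_i^k$ vectors. Hence $y_i$ exists if the constant $M_0$ is large enough. By \eqref{eq:coarse}, $d(g_i,g_j)\lesssim\ell_i$ for adjacent $i$ and $j$.

\smallskip

\emph{Projection to the $k$-skeleton.} For $i\in V$, let
\[
\psi_i(\gamma):=\big(2+\xi_i-d(\gamma,i)/\ell_i\big)_+\;.
\]
Let $\psi_*(\gamma)$ be the $(k+2)$-th largest of these numbers, and define
\[
\delta(\gamma):=\max_i\psi_i(\gamma)-\psi_*(\gamma)\;,\qquad w_i(\gamma):=\big(\psi_i(\gamma)-\psi_*(\gamma)\big)_+\;.
\]
We have $\max_i\psi_i(\gamma)>1$. So, if $\delta(\gamma)<s\le1$, then $k+2$ of the numbers $2+\xi_i-d(\gamma,i)/\ell_i$ lie in an interval of length $s$, and their indices are among the boundedly many $i$ with $d(\gamma,i)<3\ell_i$. The labels $\xi_i$ have not been used before. Therefore
\begin{equation}\label{eq:gap}
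\mathbb P\big(\delta(\gamma)<s \;\big|\; \omega,\zeta\big)\lesssim s^{k+1}\qquad\text{for }0<s\le1\;.
\end{equation}
In particular $\|w(\gamma)\|_1\geq\delta(\gamma)>0$ almost surely. The probability vector $t(\gamma):=w(\gamma)/\|w(\gamma)\|_1$ has at most $k+1$ non-zero entries.

Let $d(\gamma,\gamma')=1$, and let $I$ be the set of $i$ for which $\psi_i(\gamma)$ or $\psi_i(\gamma')$ is positive. The elements of $I$ are pairwise adjacent, and satisfy $\frac12\ell_\gamma\le\ell_i\le2\ell_\gamma$. Thus, for a suitable constant $M$, the family $(g_i)_{i\in I}$, ordered by $\chi$, satisfies the hypothesis of Proposition \ref{prop:fill}(3) at scale $\ell_\gamma$. Each $\psi_i$, and hence also $\psi_*$, changes by at most $2/\ell_\gamma$ from $\gamma$ to $\gamma'$. Consequently,
\[
\|t(\gamma)-t(\gamma')\|_1\lesssim\min\Big(1,\frac1{\ell_\gamma\,\delta(\gamma)}\Big)\;.
\]

Choose a bounded Borel set $D$ such that $G_\beta$ is the disjoint union of the sets $\lambda D$, $\lambda\in\Gamma_\beta$. We define $f'(\gamma)$ by the condition $\Phi(t(\gamma))\in f'(\gamma)D$. This rule is measurable, because there are only countably many admissible tuples. By \eqref{eq:fill}, for a generator $\gamma$,
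\[
|\alpha'(\gamma)|\lesssim1+\min\big(\ell_e,\,1/\delta(e)\big)\;.
\]
By \eqref{eq:gap}, the probability that this minimum exceeds $t\geq1$ is $\lesssim\mu\{r>t\}\,t^{-k-1}$. The proposition follows.
\end{proof}

\section{Dyadic couplings}

Consider two bilinear maps $\beta$ and $\beta'$, and set $b:=\beta'-\beta$. For a vector $w$ with non-negative integer entries, write $w=\sum_i2^iw_i$ with $w_i\in\{0,1\}^m$, and define
\[
h(w):=\sum_{i>j}2^{i+j}\,b(w_i,w_j)\;.
\]
For $w$ in the cube $Q_N:=\{0,\dots,2^N-1\}^m$ and $\epsilon\in\{0,1\}^m$, we have
\begin{equation}\label{eq:h}
|h(w)|\lesssim4^N \qquad\text{and}\qquad h(w+2^N\epsilon)=h(w)+2^Nb(\epsilon,w)\;.
\end{equation}

Let $Y$ be the $m$-th power of the group of $2$-adic integers, with Haar measure, and let $[y]_N\in Q_N$ be the residue of $y\in Y$ modulo $2^N$. For almost every $y$ and every $v\in\Z^m$, there is $N$ with $[y]_N+v\in Q_N$. We set
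\[
\sigma(y,v):=h([y]_N+v)-h([y]_N)-b([y]_N,v)\;.
\]
By \eqref{eq:h}, this does not depend on $N$, and $|\sigma(y,v)|\lesssim4^N$. Taking $N$ large, we find
\[
\sigma(y,v+v')=\sigma(y,v)+\sigma(y+v,v')+b(v,v')\;.
\]
Let $(x,v,P)\in\Gamma_\beta$ act on $Y$ by adding $v$. By the last identity and \eqref{eq:law},
\[
\alpha\colon Y\times\Gamma_\beta\to\Gamma_{\beta'}\;,\qquad\alpha\big(y,(x,v,P)\big):=\big(x,v,P+\sigma(y,v)\big)\;,
\]
is a cocycle. Each $\alpha(y,\cdot)$ is a bijection, and the inverse maps form the cocycle $\bar\alpha$ obtained by exchanging $\beta$ and $\beta'$.

\begin{thm}\label{thm:exist}
For any $\beta$ and $\beta'$, the groups $\Gamma_\beta$ and $\Gamma_{\beta'}$ admit a coupling whose two cocycles have tail $O(t^{-k-c/2})$.
\end{thm}

\begin{proof}
We first estimate the radius of $\alpha$. Given $\ell\geq1$, choose $N$ with $2^N\le\ell^{c/2}<2^{N+1}$. If $\gamma=(x,v,P)$ has length at most $\ell$, then $|v|\lesssim\ell$. So, outside a set of $y$ of measure $\lesssim\ell/2^N\lesssim\ell^{1-c/2}$, we have $[y]_N+v\in Q_N$ for all such $\gamma$. For those $y$, we get $|\sigma(y,v)|\lesssim\ell^c$, and so $|\alpha(y,\gamma)|\lesssim\ell$ by \eqref{eq:box}. We sum over the dyadic values of $\ell$, using $c\geq3$. For $K$ large, this gives $\mu\{r>t\}=O(t^{1-c/2})$. The same holds for $\bar\alpha$.

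Consider
\[
\Omega:=\Gamma_{\beta'}\times Y\times W_{\Gamma_\beta}\times W_{\Gamma_{\beta'}}\;.
\]
An element $\gamma\in\Gamma_\beta$ acts by $(\lambda,y)\mapsto(\lambda\,\alpha(y,\gamma),\,y\cdot\gamma)$ on the first two factors, and by the shift on the third. The group $\Gamma_{\beta'}$ acts by left multiplication on the first factor, and by the shift on the fourth. These actions commute. Since $\alpha(y,\cdot)$ is bijective, the set $\{\lambda=e\}$ is a fundamental domain for both, and the two cocycles are $\alpha$ and $\bar\alpha$. The underlying actions have as factors $Y\times W_{\Gamma_\beta}$ and $Y\times W_{\Gamma_{\beta'}}$, respectively.

We apply Proposition \ref{prop:smooth}, with $q=c/2-1$, to each of the two cocycles, and change the two fundamental domains accordingly.
\end{proof}

\section{The obstruction}

Set $p_0:=k+c/2$.

\begin{prop}\label{prop:obstruction}
Consider a coupling of $\Gamma_\beta$ and $\Gamma_{\beta'}$ whose two cocycles are $L^1$. Suppose that the cocycle $\alpha\colon X\times\Gamma_\beta\to\Gamma_{\beta'}$ has tail $o(t^{-p_0})$. Then there is $A\in\GL_m(\R)$ such that $\wedge^2A$ maps $\ker\hb$ into $\ker\hb'$.
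\end{prop}

\begin{proof}
Almost every ergodic component of the coupling is again a coupling \cite[Lemma 2.2]{Furman}, and its cocycles are $L^1$. Theorem \ref{thm:cantrell} gives an automorphism $\Psi$ of $G_0$ for each component. Its differential preserves the centre of $\g_0$ and the ideal \eqref{eq:centralizer}. Hence
\[
\pi\Psi(x,v,0)=(Bx,\;Av+Cx)\;,\qquad B\in\GL_k(\R),\quad A\in\GL_m(\R)\;.
\]
The matrices $A,B,C$ are the means of $\pi\circ\alpha$ over the component, so they are measurable functions of $\omega$. In what follows, $o(\cdot)$ refers to convergence in probability as $R\to\infty$, and pointwise estimates may involve constants depending on $A,B,C$.

The kernel of $\hb$ is spanned by finitely many integral elements. Let $z=\sum_{i=1}^ga_i\wedge b_i$, with $a_i,b_i\in\Z^m$, be one of them. It suffices to show that $\hb'(\wedge^2A\,z)=0$ almost surely.

\smallskip

\emph{A cylinder in $\Gamma_\beta$.} Identify $a_i$ and $b_i$ with $(0,a_i,0)$ and $(0,b_i,0)$. For an integer $R\geq1$, the word $\prod_ia_i^Rb_i^Ra_i^{-R}b_i^{-R}$ represents $(0,0,R^2\hb(z))=e$. Let $\gamma_R(j)$ be its prefix of length $j$, for $j\in\Z/4gR\Z$. Its projection to $\R^m$ is $Rv(j/R)$, where $v\colon\R/4g\Z\to\R^m$ runs once around each of the parallelograms spanned by $a_i$ and $b_i$.

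Triangulate the cylinder
\[
\Sigma_R:=(\R/4gR\Z)\times[0,R]^k
\]
by the standard subdivision of its unit cubes; it has $\lesssim R^{k+1}$ top-dimensional simplices $\tau$. To the vertex $(j,x)$ we attach the element $\gamma_R(j)\,(x,0,0)$. The two factors commute, so the elements attached to the vertices of one simplex differ by right multiplication by elements of a finite set $S$, independent of $R$. Let
\[
\rho(\omega):=1+\max_{\gamma\in S}|\alpha(\omega,\gamma)|\;,\qquad\rho_\tau:=\rho(\omega\cdot\gamma_\tau)\;,
\]
where $\gamma_\tau$ is attached to a chosen vertex of $\tau$. Each $\rho_\tau$ has the law of $\rho$, and $\mu\{\rho>t\}=o(t^{-p_0})$.

Let $F\colon\Sigma_R\to G_{\beta'}=\R^k\times\R^m\times\Pol$ be affine on each simplex, with the value $\alpha(\omega,\gamma)$ at the vertex attached to $\gamma$. We compare $\pi F$ with
\[
F_0(s,x):=\big(Bx,\;A\,Rv(s/R)+Cx\big)\;.
\]
We claim that
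\begin{equation}\label{eq:sup}
U:=\sup_{\Sigma_R}|\pi F-F_0|=o(R)\;.
\end{equation}
Indeed, consider $u_R:=R^{-1}(\pi F-F_0)(R\,\cdot)$ on $\Sigma_1$. It tends to zero in probability at each point, by Theorem \ref{thm:cantrell}; note that the central coordinate of $\gamma_R(j)$ is $O(R^2)$, which is negligible with respect to $R^c$. On $\tau/R$, its gradient is $\lesssim\rho_\tau$. Since $p_0>k+1$, we can choose $q>k+1=\dim\Sigma_1$ with $\rho\in L^q$. By Morrey's inequality, the H\"older seminorms of $u_R$ of exponent $1-(k+1)/q$ are bounded in probability. This proves \eqref{eq:sup}.

\smallskip

\emph{Choice of levels.} We call $\tau$ \emph{heavy} if $\rho_\tau>R^{2/c}$, and \emph{light} otherwise. The tail of $\rho$ gives, as $t\to\infty$,
\[
\mathbb E\big[\rho^k\,\mathbf 1_{\rho>t}\big]=o(t^{-c/2})\qquad\text{and}\qquad\mathbb E\big[\rho^{k+c}\,\mathbf 1_{\rho\le t}\big]=o(t^{c/2})\;.
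\]
Taking $t=R^{2/c}$, we obtain
\begin{equation}\label{eq:sums}
\sum_{\tau\text{ heavy}}\rho_\tau^{k}=o(R^k)\qquad\text{and}\qquad\sum_{\tau\text{ light}}\rho_\tau^{k+c}=o(R^{k+2})\;.
\end{equation}

Let $Z\subset\R^k$ be the union of the $x$-projections of the sets $F(\tau)$, for $\tau$ heavy. It is compact, and its measure is $o(R^k)$ by \eqref{eq:sums}. Hence there is a smooth function $\varphi\colon\R^k\to[0,1]$, supported in $B\big([R/4,3R/4]^k\big)\setminus Z$, such that
\begin{equation}\label{eq:phi}
\int\varphi=|\det B|\,(R/2)^k+o(R^k)\;.
\end{equation}
By \eqref{eq:sup}, with probability tending to one, $\varphi(x)$ vanishes along the linear homotopy from $F_0$ to $\pi F$ restricted to $\partial\Sigma_R$. We work on this event.

\smallskip

\emph{Two evaluations of one integral.} Set $dx:=dx_1\wedge\dots\wedge dx_k$, and consider the $\R^n$-valued form
\[
\eta:=\varphi(x)\,\beta'(v,dv)\wedge dx
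\]
on $\R^k\times\R^m$. Since $d\varphi\wedge dx=0$, the form $d\eta$ has coefficients $\lesssim1$. We apply Stokes' theorem to the linear homotopy, and use \eqref{eq:sup} and $\rho\in L^{k+1}$:
\[
\Big|\int_{\Sigma_R}(\pi F)^*\eta-\int_{\Sigma_R}F_0^*\eta\Big|\lesssim U\sum_\tau\rho_\tau^{k+1}=o(R^{k+2})\;.
\]
The integral of $\beta'(v,dv)$ around a parallelogram spanned by $a$ and $b$ is $\hb'(a\wedge b)$. Integrating first in $s$ and using \eqref{eq:phi}, we get
\begin{equation}\label{eq:first}
\int_{\Sigma_R}(\pi F)^*\eta=\pm\,2^{-k}\,|\det B|\;\hb'(\wedge^2A\,z)\;R^{k+2}+o(R^{k+2})\;.
\end{equation}

On the other hand, write $P(y)=\sum_\nu P_\nu y^\nu$. By \eqref{eq:law}, the $\R^n$-valued form
\[
\theta:=\sum_\nu x^\nu\,dP_\nu-\beta'(v,dv)
\]
is left-invariant on $G_{\beta'}$, and
\[
\varphi(x)\,\theta\wedge dx=d\big(\varphi(x)\,P(x)\,dx\big)-\pi^*\eta\;.
\]
As $\varphi(x)$ vanishes on $F(\partial\Sigma_R)$, it follows that
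\[
\int_{\Sigma_R}(\pi F)^*\eta=-\sum_\tau\int_\tau F^*\big(\varphi(x)\,\theta\wedge dx\big)\;.
\]
The heavy simplices do not contribute, by the choice of $\varphi$. For a light one, move a vertex of $F(\tau)$ to $e$ by a left translation, which is affine and preserves $\theta$ and $dx$. By \eqref{eq:box} and convexity, we then have $|x|+|v|\lesssim\rho_\tau$ and $|P_\nu|\lesssim\rho_\tau^{c-|\nu|}$ on the whole simplex. So, on its edge vectors, $\theta$ is $\lesssim\rho_\tau^c$ and each $dx_i$ is $\lesssim\rho_\tau$. The contribution of $\tau$ is therefore $\lesssim\rho_\tau^{k+c}$, and \eqref{eq:sums} yields
\[
\int_{\Sigma_R}(\pi F)^*\eta=o(R^{k+2})\;.
\]
Comparing with \eqref{eq:first}, we conclude that $\hb'(\wedge^2A\,z)=0$ almost surely.
\end{proof}

We can now prove the classification.

\begin{thm}\label{thm:main}
Suppose that $G_\beta$ and $G_{\beta'}$ are not isomorphic, and set $p_0:=k+c/2$. Then $\Gamma_\beta$ and $\Gamma_{\beta'}$ admit a coupling whose two cocycles have tail $O(t^{-p_0})$, and no coupling whose two cocycles have tail $o(t^{-p_0})$. In particular, they are $L^p$ measure equivalent if and only if $p<k+c/2$.
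\end{thm}

\begin{proof}
The existence statement is Theorem \ref{thm:exist}. Suppose that both cocycles of some coupling have tail $o(t^{-p_0})$; then they are $L^1$. By Proposition \ref{prop:obstruction}, applied in both directions, $\ker\hb$ and $\ker\hb'$ have the same dimension, and $\wedge^2A$ maps the first onto the second for some $A\in\GL_m(\R)$. So there is $T\in\GL_n(\R)$ with $\hb'\circ\wedge^2A=T\circ\hb$. Then $(x,v,P)\mapsto(x,Av,T\circ P)$ is an isomorphism $\g_\beta\to\g_{\beta'}$, a contradiction.
\end{proof}

If $G_\beta\cong G_{\beta'}$, then $\Gamma_\beta$ and $\Gamma_{\beta'}$ are cocompact lattices in the same group, and so they are $L^p$ measure equivalent for every $p$.

\section{Examples: Heisenberg factors and pencils}

By \eqref{eq:centralizer}, the isomorphism class of $G_\beta$ determines that of the two-step nilpotent Lie algebra $\R^m\oplus\Pol$, whose bracket is $\hb$. We use this to distinguish the groups below.

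\begin{ex}
Take $n=1$, and let $\hb$ have rank $2r\le m$. Then $G_\beta$ is the product of $\R^{m-2r}$ with the central product of $J^{c-1}(\R^k,\R)$ and the Heisenberg group of dimension $2r+1$. For any two different values of $r$, the interval of exponents is $[0,k+c/2)$.

For $k=1$ and $m=2$, the two groups are $H_c$ and its Carnot group, and the interval is $[0,1+c/2)$.

For $c=3$ and $m=2$, the Lie algebra with $r=1$ has a basis $X_i$, $Y_{ij}=Y_{ji}$, $U_i$, $Z$, $V_1$, $V_2$, where $1\le i,j\le k$, and the non-trivial brackets
\[
[X_i,Y_{jl}]=\delta_{ij}U_l+\delta_{il}U_j\;,\qquad[X_i,U_j]=\delta_{ij}Z\;,\qquad[V_1,V_2]=Z\;.
\]
Its Carnot algebra is obtained by deleting the last bracket. The two groups are $L^p$ measure equivalent exactly for $p<k+3/2$.
\end{ex}

\medskip

Finally, take $c=3$, $m=8$, and $n=2$. For an integer $N\geq3$, set $(\lambda_1,\dots,\lambda_4):=(0,1,2,N)$ and
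\[
\beta_N(v,v'):=\sum_{i=1}^4v_{2i-1}\,v'_{2i}\;(1,\lambda_i)\;.
\]
The Pfaffian of the pencil of alternating forms defined by $\hb_N$ is $\prod_i(s+\lambda_it)$. The cross-ratio of its roots, up to permutations, is an invariant of $G_{\beta_N}$, and it takes infinitely many values. Choosing $k$ with $k+3/2>p$ in Theorem \ref{thm:exist}, we get the following.

\begin{cor}\label{cor:family}
For every $p<\infty$, there are infinitely many finitely generated torsion-free nilpotent groups of class three which are pairwise $L^p$ measure equivalent and have pairwise non-isomorphic real Malcev completions.
\end{cor}

\end{document}
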